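\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\DD}{\mathbf D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Local estimates and bilinear multipliers for $C^1$ and Lipschitz domains.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the characteristic function of every bounded planar domain with $C^1$ boundary is a bilinear Fourier multiplier in the local $L^2$ range. Outside the closure of this range the result fails for a $C^\infty$ domain, and for a Lipschitz domain it can fail for all exponents. For the region on one side of a Lipschitz graph over a coordinate axis, the threshold is the Lipschitz constant $1$. The proof uses local $L^2$ estimates with off-diagonal decay in place of kernel bounds.
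\end{abstract}

\tableofcontents

\section{Introduction}

Write a Schwartz function on the line as $f(x)=\int\widehat f(\xi)e^{ix\xi}d\xi$. To a measurable set $\Omega\subset\R^2$ corresponds the bilinear operator
$$T_\Omega(f,g)(x):=\iint_\Omega\widehat f(\xi)\,\widehat g(\eta)\,e^{ix(\xi+\eta)}\,d\xi\,d\eta .$$
When $\Omega$ is the whole plane this is the product $fg$, and H\"older's inequality gives
\begin{equation}\label{holder}
\|T_\Omega(f,g)\|_r\le C\|f\|_p\|g\|_q,\qquad \frac1r=\frac1p+\frac1q .
\end{equation}
We call $\Omega$ a \emph{multiplier of type $(p,q)$} if (\ref{holder}) holds for all Schwartz functions. The letter $r$ always denotes the exponent in (\ref{holder}). How regular must the boundary of a domain be for the domain to be a multiplier?

By duality, the three frequencies $\xi,\eta,-\xi-\eta$ and the three exponents $p,q,r'$ may be permuted simultaneously when $1<p,q,r<\infty$. The \emph{local $L^2$ range} is the symmetric region
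$$2<p,q,r'<\infty .$$
The directions of the lines $\xi=0$, $\eta=0$ and $\xi+\eta=0$ are called \emph{degenerate}.

\medskip
The first examples are half-planes. Those with a nondegenerate boundary give the bilinear Hilbert transforms, which were bounded by M.~Lacey and C.~Thiele \cite{LT1,LT2}. Bounds that are uniform as the boundary approaches a degenerate direction are harder. They are due to C.~Thiele \cite{Th}, L.~Grafakos and X.~Li \cite{GL1,Li1}, and G.~Uraltsev and M.~Warchalski \cite{UW}. A bounded $C^1$ domain has tangents in every direction, so a bound for any such domain contains uniform bounds for half-planes.

Curved boundaries were first studied by C.~Muscalu \cite{Mu}. Grafakos and Li \cite{GL2} proved that the disc is a multiplier for $2\le p,q<\infty$, $1<r\le2$. C.~Demeter and S.~Gautam \cite{DG} treated a lacunary polygon. O.~Saari and C.~Thiele \cite{ST} and V.~Ciccone \cite{Ci} treated exponential and other special curves. J.~Chen, M.~Hsu and F.~Lin \cite{CHL} obtained local $L^2$ bounds for symbols singular on Lipschitz curves that stay away from the degenerate directions.

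In these results the boundary either avoids the degenerate directions or approaches them in a prescribed way. The problem for smooth domains is mentioned by Li \cite{Li2}. F.~Bernicot and P.~Germain \cite{BG} ask which compact sets are multipliers, and for general sets they obtain estimates away from the scaling (\ref{holder}). To our knowledge the problem was open even for bounded $C^\infty$ domains. The difficulty is that a smooth curve can oscillate around a degenerate line and meet it in an arbitrary compact set. Then $T_\Omega$ involves linear Fourier multipliers that are bounded only on $L^2$, and whose kernels have no useful pointwise bounds.

\medskip
We deal with this by an idea of Bernicot \cite{Be}. He considered symbols singular along a line, for which pointwise kernel bounds also fail. He showed that the part of the symbol at distance at least $|I|^{-1}$ from the line still acts locally at the scale $|I|$, in the sense of averaged off-diagonal estimates, and he summed these local estimates to get global ones. We apply this principle at every distance from a rough curve. Only local $L^2$ estimates with off-diagonal decay of order one survive, and they turn out to be enough.

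Our main result is the following.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] Every bounded domain with $C^1$ boundary is a multiplier in the local $L^2$ range.
\item[(ii)] There is a bounded domain with $C^\infty$ boundary which is not a multiplier of type $(p,q)$ for any $1\le p,q\le\infty$ with $p<2$, $q<2$ or $r>2$.
\item[(iii)] There is a bounded Lipschitz domain which is not a multiplier of type $(p,q)$ for any $1\le p,q\le\infty$.
\end{enumerate}
\end{thm}

The positive part comes from a scale invariant estimate for graphs. The function $a$ below need not be monotone or convex.

\begin{thm}\label{thm:graph}
Let $a:\R\to\R$ be such that $\varphi(\eta):=\eta+a(\eta)$ satisfies
$$L^{-1}|\eta-\eta'|\le|\varphi(\eta)-\varphi(\eta')|\le L|\eta-\eta'|\qquad(\eta,\eta'\in\R).$$
Then $\Omega_a:=\{\xi<a(\eta)\}$ is a multiplier of type $(p,q)$ whenever
$$1<p<\infty,\qquad 2<q<\infty,\qquad r<2 ,$$
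with a constant depending only on $p,q,L$.
\end{thm}

We shall see that neither $q<2$ nor $r>2$ can be allowed here.

For Lipschitz curves, what matters is the number of degenerate directions available to the curve. Let $(s,t)$ be linear coordinates on the frequency plane and let $\K$ be the double cone $\{|t|\le|s|\}$. A \emph{$\K$-domain} is a set $\{t>\gamma(s)\}$ with $\gamma$ a $1$-Lipschitz function.

\begin{thm}\label{thm:cone}
\begin{enumerate}
\item[(i)] If $\K$ contains at most one degenerate direction, then all $\K$-domains are multipliers in the local $L^2$ range, with uniform bounds. If it contains none, the same holds for $1<p,q<\infty$, $r>2/3$.
\item[(ii)] If two degenerate directions are interior to $\K$, then some $\K$-domain is not a multiplier of type $(p,q)$ for any $1<p,q,r<\infty$.
\end{enumerate}
\end{thm}

For a graph $\xi=a(\eta)$ the degenerate slopes are $0$ and $-1$. This gives the threshold announced in the abstract.

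\begin{cor}\label{cor}
If $\|a'\|_\infty<1$, then $\Omega_a$ is a multiplier in the local $L^2$ range. For every $\varepsilon>0$ there is a function $a$ with $\|a'\|_\infty\le1+\varepsilon$ such that $\Omega_a$ is not a multiplier for any $1<p,q,r<\infty$.
\end{cor}

\begin{rem}
We use the principle of \cite{Be} but none of its theorems, and we borrow several other ideas. The mass and its covering lemma are operator versions of those in the proofs of Carleson's theorem by C.~Fefferman \cite{Fe} and Lacey and Thiele \cite{LT3}. Summation by parts over scales, and counting the boundary intervals of a tree, come from the work on uniform bounds \cite{Th,GL1,MTT2,UW}. Tents with a continuous frequency parameter are taken from Y.~Do and C.~Thiele \cite{DT}. The counterexamples use K.~de Leeuw's restriction argument \cite{dL} and J.~Bourgain's way of placing martingales on lacunary frequencies \cite{Bo}.
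\end{rem}

The paper is organized as follows. Section \ref{sec:graph} proves Theorem \ref{thm:graph} from an estimate on a single tent, which is proved in Section \ref{sec:tent}. Section \ref{sec:domains} deduces the positive parts of Theorems \ref{thm:main} and \ref{thm:cone}. Section \ref{sec:counter} contains the counterexamples.

\section{Proof of Theorem \ref{thm:graph}.}\label{sec:graph}

We may assume that $L$ is an integer. In this section and the next, implicit constants depend only on $L$ and on the exponents. We write $\M$ for the Hardy--Littlewood maximal operator. For an interval $I$ with centre $c(I)$ we set
$$w_I(x):=\Big(1+\frac{|x-c(I)|^2}{|I|^2}\Big)^{-1/2}.$$

\subsection{Reduction to a model form.}

Put
$$a_1(\xi):=\xi,\qquad a_2(\eta):=a(\eta),\qquad a_3(\zeta):=\zeta-\varphi^{-1}(\zeta).$$
These functions are $2L$-Lipschitz. We write $m(D)$ for the Fourier multiplier with symbol $m$, and $m(A_j)$ for the one with symbol $m\circ a_j$. We have $a_3(\xi+\eta)-\xi=\varphi^{-1}(\varphi(\eta))-\varphi^{-1}(\xi+\eta)$ and $\varphi(\eta)-(\xi+\eta)=a_2(\eta)-\xi$. Hence
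\begin{equation}\label{geom}
L^{-1}|a_2(\eta)-\xi|\le|a_3(\xi+\eta)-\xi|\le L|a_2(\eta)-\xi| .
\end{equation}

Let $\psi_1$ be a smooth even probability density supported in $[-1,1]$, and let $H$ be its distribution function. With $K:=11L$, put
$$\psi_2(t):=H(2t-2K)-H(t/2-K).$$
This function is supported in $[10L,24L]$. Let $Z,Z'$ be independent with density $\psi_1$, and let $\Phi(t):=\mathbb P(t+Z-Z'/2>K)$. Since $Z-2Z'$ and $2Z-Z'$ have the same law,
$$\int\psi_1(u)\psi_2(t+u)\,du=\Phi(t)-\Phi(t/2).$$
The function $\Phi$ vanishes on $(-\infty,1]$ and equals $1$ near $+\infty$. So by telescoping, with bounded partial sums,
\begin{equation}\label{partition}
\one_{\xi<\lambda}=\sum_{k\in\Z}2^{-k}\int_\R\psi_1\big(2^{-k}(\xi-\theta)\big)\,\psi_2\big(2^{-k}(\lambda-\theta)\big)\,d\theta .
\end{equation}

Fix the constants
$$C_1:=30L^2,\qquad C_0:=C_1+4,\qquad R:=2C_0 .$$
Let $\psi_3$ be smooth, equal to $1$ on $\{6\le|t|\le28L^2\}$ and supported in $\{5\le|t|\le C_1\}$. Let $\chi$ be a real Schwartz function of integral $1$ with spectrum in $[-\frac1{4L},\frac1{4L}]$. For a dyadic interval $I$ put $\chi_I:=\one_I*|I|^{-1}\chi(\cdot/|I|)$. At each scale these functions sum to $1$.

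For $f_1,f_2,f_3\in L^2$, a dyadic interval $I$ and $\theta\in\R$, define
$$u_j=u_j^{I,\theta}:=\psi_j\big(|I|(A_j-\theta)\big)f_j,\qquad
\Lambda(I,\theta):=\int\chi_I\,u_1u_2\overline{u_3}\,dx .$$
For a finite family $\mathcal F$ of dyadic intervals put
$$T_{\mathcal F}(f_1,f_2):=\sum_{I\in\mathcal F}\chi_I\,|I|\int u_1u_2\,d\theta,\qquad
\Lambda_{\mathcal F}:=\sum_{I\in\mathcal F}|I|\int\Lambda(I,\theta)\,d\theta .$$
The integrals converge absolutely by Proposition \ref{prop:local} below.

If $\xi$ is a frequency of $\chi_Iu_1$ and $\eta$ is a frequency of $u_2$, then $|I||\xi-\theta|\le2$ and $8L\le|I||a_2(\eta)-\xi|\le26L$. By (\ref{geom}), $6\le|I||a_3(\xi+\eta)-\theta|\le28L^2$. So $u_3$ may be replaced by $f_3$ in $\Lambda(I,\theta)$, and
$$\Lambda_{\mathcal F}=\langle T_{\mathcal F}(f_1,f_2),f_3\rangle .$$

Let $\DD$ be the family of dyadic intervals of length at least $\ell$ contained in a dyadic interval $I_*$. All estimates will be uniform in $\ell>0$ and $I_*$.

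\begin{thm}\label{thm:rwt}
Let $\{i,j\}=\{2,3\}$, and let $\alpha_1+\alpha_2+\alpha_3=1$ with
$$0<\alpha_1<1,\qquad \tfrac12-\min(\alpha_1,1-\alpha_1)<\alpha_i<\tfrac12 .$$
For all sets $E_1,E_2,E_3$ of finite positive measure there is $E_j'\subset E_j$ with $|E_j'|\ge|E_j|/2$ such that
$$|\Lambda_\DD|\lesssim|E_1|^{\alpha_1}|E_2|^{\alpha_2}|E_3|^{\alpha_3}$$
whenever $|f_1|\le\one_{E_1}$, $|f_i|\le\one_{E_i}$ and $|f_j|\le\one_{E_j'}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
We use the interpolation theorem for restricted weak type \cite[Section 3]{MTT1}. It says that estimates of the above form imply the bound $L^p\times L^q\to L^r$ for $T_\DD$ whenever $p,q<\infty$ and $(1/p,1/q,1-1/r)$ is interior to the convex hull of the triples $\alpha$. Here that interior is the triangle with vertices
$$(0,\tfrac12,\tfrac12),\qquad(1,\tfrac12,-\tfrac12),\qquad(1,-\tfrac12,\tfrac12),$$
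that is, $\{\alpha_1<1,\ \alpha_2<\frac12,\ \alpha_3<\frac12\}$. So the operators $T_\DD$ are uniformly bounded in the range of Theorem \ref{thm:graph}.

By subtraction, the same holds for the sum over $I\subset I_*$ with $\ell\le|I|<\ell'$. Let $I_*$ increase to each of the two half-lines and add the results. Then let $\ell\to0$ and $\ell'\to\infty$. For Schwartz functions these sums converge pointwise to $T_{\Omega_a}(f_1,f_2)$, by (\ref{partition}) with $\lambda=a(\eta)$. Fatou's lemma ends the proof.
\end{proof}

\subsection{Local estimates and mass.}

\begin{lem}\label{lem:off}
Let $I$ be an interval. Let $m$ be a Lipschitz function with values in a Hilbert space, with $|m|\le1$ and $|m'|\le|I|$. Then for $0\le\beta\le2$,
\begin{equation}\label{off}
\int|m(D)u|^2w_I^\beta\lesssim\int|u|^2w_I^\beta .
\end{equation}
If $|m^{(n)}|\lesssim_n|I|^n$ for all $n$, then (\ref{off}) holds for every $\beta\ge0$.
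\end{lem}

\begin{proof}
We may assume that $c(I)=0$ and $|I|=1$. The Fourier transform identifies $L^2(w_I^\beta)$ with the Sobolev space $H^{-\beta/2}$. Multiplication by $m^*$ is bounded on $H^0$ and $H^1$, and in the second case on every $H^n$. The claim follows by duality and interpolation.
\end{proof}

For $j=1$ there are also pointwise bounds. If $m$ is a fixed smooth compactly supported function, the rapid decay of its Fourier transform gives
\begin{equation}\label{peetre}
\big|m\big(|I|(D-\theta)\big)u\big|\lesssim w_I^{-1}\inf_I\M u .
\end{equation}
The next proposition is our analogue of the local estimate of \cite{Be}.\begin{prop}\label{prop:local}
For every dyadic interval $I$,
$$|I|\int|\Lambda(I,\theta)|\,d\theta\lesssim\inf_I\M f_1\,\Big(\int|f_2|^2w_I^2\Big)^{1/2}\Big(\int|f_3|^2w_I^2\Big)^{1/2}.$$
\end{prop}

\begin{proof}
By (\ref{peetre}), $|\chi_Iu_1|\lesssim w_I^2\inf_I\M f_1$. Apply the Cauchy--Schwarz inequality in $(x,\theta)$. Then apply Lemma \ref{lem:off} to the symbols $\psi_j(|I|(a_j-\theta))$, $j=2,3$, regarded as taking values in $L^2(|I|\,d\theta)$.
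\end{proof}

Fix a smooth function $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$. Put $\beta_1:=4$ and $\beta_2=\beta_3:=3/2$.

\begin{df}
The \emph{mass} of $f_j$ at $(I,\theta)$ is
$$\mu_j(I,\theta):=\Big(\frac1{|I|}\int\big|\phi\big(|I|(A_j-\theta)\big)f_j\big|^2w_I^{\beta_j}\Big)^{1/2}.$$
For any function $u$ we also write $[u]_I:=\big(|I|^{-1}\int|u|^2w_I^{10}\big)^{1/2}$.
\end{df}

Let $m$ be smooth and supported in $[-\rho,\rho]$, with $\rho$ an integer. Then $m=\sum_{|n|\le\rho}m_n\phi(\cdot-n)$ with smooth compactly supported $m_n$. So Lemma \ref{lem:off} gives
\begin{equation}\label{bump}
\frac1{|I|}\int\big|m\big(|I|(A_j-\theta)\big)f_j\big|^2w_I^{\beta_j}\lesssim\sup_{|I||\theta'-\theta|\le\rho}\mu_j(I,\theta')^2 ,
\end{equation}
with a constant depending also on $\rho$ and on bounds for $m$ and its derivatives.

If the spectrum of $v_1$ lies in an interval of length $O(|I|^{-1})$, a smooth reproducing kernel gives $|v_1|\lesssim w_I^{-5}[v_1]_I$. In that case
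\begin{equation}\label{lochol}
\int|v_1v_2v_3|\,w_I^{20}\lesssim|I|\,[v_1]_I[v_2]_I[v_3]_I .
\end{equation}
In particular
\begin{equation}\label{onetile}
|\Lambda(I,\theta)|\lesssim|I|\prod_{j=1}^3\ \sup_{|I||\theta'-\theta|\le C_1}\mu_j(I,\theta').
\end{equation}

\begin{lem}\label{lem:mass}
Let $j\in\{1,2,3\}$ and $\sigma>0$. There is a countable family of pairs $(J,\theta_J)$, with $J$ dyadic and $\sum|J|\lesssim\sigma^{-2}\|f_j\|_2^2$, which has the following property. If $I$ is dyadic and $\mu_j(I,\theta)>\sigma$, then $I\subset J$ and $|I||\theta-\theta_J|\le4$ for one of the pairs.
\end{lem}

\begin{proof}
We drop the index $j$. We have $w_I^{3/2}\lesssim\sum_{l\ge0}2^{-3l/2}\one_{2^lI}$. So if $\mu(I,\theta)>\sigma$, there is $l\ge0$ such that, with $Q:=2^lI$ and a small constant $c$,
$$\frac1{|Q|}\int_Q\big|\phi\big(|I|(A-\theta)\big)f\big|^2>\sigma_l^2:=c\,2^{l/4}\sigma^2 .$$
In this case put $\omega:=\{\lambda:|I||\lambda-\theta|\le2\}$, and call the rectangle $Q\times\omega$ \emph{$l$-heavy}.

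We claim that every finite disjoint family of $l$-heavy rectangles satisfies
\begin{equation}\label{disj}
\sum_n|Q_n|\lesssim\sigma_l^{-2}\|f\|_2^2 .
\end{equation}
Order the family so that $|Q_n|$ is nonincreasing, and put $m_n:=\phi(|I_n|(\cdot-\theta_n))$. Choose $e_n$ supported in $Q_n$ with $\|e_n\|_2^2=|Q_n|$ and $\langle m_n(A)f,e_n\rangle\ge\sigma_l|Q_n|$. By the Cauchy--Schwarz inequality, it is enough to show that $\|\sum m_n(A)e_n\|_2^2\lesssim\sum|Q_n|$. After expanding the square, this follows from
\begin{equation}\label{ttstar}
\Big\|\sum_{n'\in N(n)}(m_nm_{n'})(A)e_{n'}\Big\|_{L^2(Q_n)}\lesssim|Q_n|^{1/2},
\end{equation}
where $N(n):=\{n'\ge n:\omega_{n'}\cap\omega_n\neq\emptyset\}$.

For $n'\in N(n)$, the interval $\omega_{n'}$ contains an endpoint of $\omega_n$. So no point belongs to more than two of the intervals $Q_{n'}$. Since $|I_{n'}|\le|I_n|$, we can write
$$m_{n'}(\theta_n+t/|I_n|)\,\phi(t/2)=\int c_{n'}(s)e^{ist}ds,\qquad|c_{n'}(s)|\lesssim(1+|s|)^{-3}.$$
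With $\phi_s(t):=e^{ist}\phi(t)$, the function in (\ref{ttstar}) equals
$$\int\phi_s\big(|I_n|(A-\theta_n)\big)\Big(\sum_{n'\in N(n)}c_{n'}(s)e_{n'}\Big)ds .$$
By Lemma \ref{lem:off}, the operator in this formula has norm $O(1+|s|)$ on $L^2(w_{Q_n}^2)$. Moreover $w_{Q_n}$ is comparable to a constant on each $Q_{n'}$, so
$$\sum_{n'\in N(n)}\int|e_{n'}|^2w_{Q_n}^2\lesssim\sum_{n'\in N(n)}\int_{Q_{n'}}w_{Q_n}^2\lesssim|Q_n| .$$
This proves (\ref{ttstar}), and so (\ref{disj}).

By (\ref{disj}), the lengths $|Q|$ of the $l$-heavy rectangles are bounded. Select a disjoint family of them greedily, taking the lengths in decreasing order. Every $l$-heavy rectangle $Q\times\omega$ meets a selected one with $|Q_n|\ge|Q|$. Then $I\subset3Q_n$ and $|I||\theta-\theta_n|\le4$. Cover each $3Q_n$ by at most five dyadic intervals $J$ of length $|Q_n|$, and put $\theta_J:=\theta_n$. Summing (\ref{disj}) over $l$ gives the lemma.
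\end{proof}

\begin{df}
A family of dyadic intervals is \emph{upward closed} if its lengths are bounded below and it contains every dyadic interval that contains one of its members. For such a family $\I$ and a dyadic interval $J$, we write $\I(J):=\{I\in\I:I\subset J\}$. The \emph{tent} with top $(J,\theta_0)$ is the set of pairs $(I,\theta)$ with $I\subset J$ dyadic and $|I||\theta-\theta_0|\le C_0$.
\end{df}

The following estimate is proved in Section \ref{sec:tent}.

\begin{thm}\label{thm:tent}
Let $\I$ be upward closed and let $\theta_0\in\R$. Suppose that for $j=1,2,3$,
\begin{equation}\label{light}
\mu_j(I,\theta)\le\sigma_j\qquad\text{whenever } I\in\I\text{ and }|I||\theta-\theta_0|\le8R .
\end{equation}
Then for every dyadic interval $J$ and every $|t|\le C_0$,
$$\Big|\sum_{I\in\I(J)}\Lambda\big(I,\theta_0+t/|I|\big)\Big|\lesssim\sigma_1\sigma_2\sigma_3|J| .$$
\end{thm}

\subsection{Proof of Theorem \ref{thm:rwt}.}

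\step{First step: a general estimate.}
Let $\G$ be upward closed, with lengths at least $\ell$, and put $S_j:=\sup\{\mu_j(I,\theta):I\in\G,\ \theta\in\R\}$. We show that
\begin{equation}\label{general}
|\Lambda_{\G(I_*)}|\lesssim\prod_{j=1}^3S_j^{1-2\vartheta_j}\|f_j\|_2^{2\vartheta_j}
\qquad\text{if }0<\vartheta_j<\tfrac12,\quad\textstyle\sum_j\vartheta_j=1 .
\end{equation}
We may assume that all $S_j$ are positive.

For $n\in\Z$, apply Lemma \ref{lem:mass} to each $f_j$ with $\sigma=2^{-n/2}\|f_j\|_2$. Keep the pairs with $|J|\ge\ell$, and call the tents with these tops the tents of level $n$. Their tops have total length $O(2^n)$. So each level is finite, and the very negative levels are empty. List all the tents in order of increasing level.

Let $T$ be a tent of level $n$ with top $(J,\theta_0)$, and put
$$\sigma_j:=\min\big(S_j,\,2^{(1-n)/2}\|f_j\|_2\big).$$
Let $T'$ be the set of $(I,\theta)\in T$ with $I\in\G(I_*)$ which belong to no earlier tent. Since $C_0=C_1+4$, Lemma \ref{lem:mass} at level $n-1$ and (\ref{onetile}) give
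\begin{equation}\label{sup}
|\Lambda(I,\theta)|\lesssim\sigma_1\sigma_2\sigma_3|I|\qquad\text{on }T'.
\end{equation}
For the same reason, $\Lambda(I,\theta)=0$ if $I\in\G$ and $(I,\theta)$ belongs to no tent. We claim that $T'$ contributes $O(\sigma_1\sigma_2\sigma_3|J|)$ to $\Lambda_{\G(I_*)}$.

Call $I\in\G$ \emph{bad} if some earlier tent has a top $(J',\theta')$ with $I\subset J'$ and $|I||\theta'-\theta_0|\le9R$. The intervals of $\G$ that are not bad form an upward closed family $\I$. It satisfies (\ref{light}), again by Lemma \ref{lem:mass} at level $n-1$. If $I\in\I$ and $I\subset J\cap I_*$, then $T'$ contains every $(I,\theta)$ with $|I||\theta-\theta_0|\le C_0$, because $2C_0\le9R$. So Theorem \ref{thm:tent}, integrated in $t$, bounds the contribution of these intervals.

Now let $I'$ be maximal among the bad intervals contained in $J$, and let $(J',\theta')$ be the corresponding top. For $I\subset I'$, the set $\{\theta:(I,\theta)\in T'\}$ lies in the difference of two intervals of equal length, centred at $\theta_0$ and $\theta'$. Its measure is therefore at most $|\theta'-\theta_0|\le9R/|I'|$. By (\ref{sup}), the intervals $I\subset I'$ contribute at most a constant times
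$$\sigma_1\sigma_2\sigma_3\sum_{I\subset I'}\frac{|I|^2}{|I'|}=2\sigma_1\sigma_2\sigma_3|I'| .$$
The intervals $I'$ are disjoint, so the claim follows.

Write $2^{n_j}:=\|f_j\|_2^2/S_j^2$. For the next computation we may assume that $n_1\le n_2\le n_3$. Summing over all tents gives
\begin{align*}
|\Lambda_{\G(I_*)}|&\lesssim S_1S_2S_3\sum_{n\in\Z}2^n\prod_j\min\big(1,2^{(n_j-n)/2}\big)\\
&\lesssim S_1S_2S_3\,2^{(n_1+n_2)/2}(1+n_3-n_2).
\end{align*}
This implies (\ref{general}), because
$$\sum_j\vartheta_jn_j-\tfrac12(n_1+n_2)=(\tfrac12-\vartheta_1)(n_3-n_1)+(\tfrac12-\vartheta_2)(n_3-n_2).$$

\step{Second step: the exceptional set.}
From now on $i$ and $j$ are as in Theorem \ref{thm:rwt}. Put $\lambda_1:=|E_1|/|E_j|$, $\lambda_i:=|E_i|/|E_j|$ and
$$O:=\{\M\one_{E_1}>C\lambda_1\}\cup\{\M\one_{E_i}>C\lambda_i\},\qquad O':=\bigcup_{I\subset O\text{ dyadic}}3I .$$
For $C$ large we have $|O'|\le3|O|\le|E_j|/2$. Let $E_j':=E_j\setminus O'$.

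The family $\G:=\{I:|I|\ge\ell,\ I\not\subset O\}$ is upward closed. By (\ref{peetre}) and Lemma \ref{lem:off},
$$S_1\lesssim\min(1,\lambda_1),\qquad S_i^2\lesssim\min(1,\lambda_i),\qquad S_j\lesssim1 .$$
Choose $\vartheta_i=\alpha_i$ and $\frac12-\alpha_i<\vartheta_1<\min(\alpha_1,1-\alpha_1)$. Then (\ref{general}) gives
$$|\Lambda_{\G(I_*)}|\lesssim|E_j|\min\big(\lambda_1^{\vartheta_1},\lambda_1^{1-\vartheta_1}\big)\lambda_i^{\alpha_i}\le|E_j|\lambda_1^{\alpha_1}\lambda_i^{\alpha_i},$$
which is the required bound.

\step{Third step: the intervals contained in $O$.}
For $l\ge0$, let $\mathcal F_l$ be the family of $I\in\DD$ with $I\subset O$ and
$$2^l|I|\le\dist(I,\R\setminus O')<2^{l+1}|I| .$$
These families partition $\DD\setminus\G$, and each of them has bounded overlap. For $I\in\mathcal F_l$ we have
$$\int|f_j|^2w_I^2\lesssim2^{-l}|I|,\qquad\int|f_i|^2w_I^2\lesssim\min(1,2^l\lambda_i)|I| .$$
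The first bound uses the support of $f_j$. The second uses a point outside $O$ at distance $O(2^l|I|)$ from $I$. By Proposition \ref{prop:local},
$$|\Lambda_{\mathcal F_l}|\lesssim2^{-l/2}(2^l\lambda_i)^{\alpha_i}\int_O\M f_1\lesssim2^{-l(1/2-\alpha_i)}\lambda_i^{\alpha_i}\,|O|^{1-\alpha_1}|E_1|^{\alpha_1}.$$
Since $\alpha_i<1/2$, we can sum over $l$. This proves Theorem \ref{thm:rwt}.\qed

\section{Proof of Theorem \ref{thm:tent}.}\label{sec:tent}

Multiplying $f_1$ and $f_3$ by $e^{-i\theta_0x}$, and replacing $a$ by $a-\theta_0$, reduces the theorem to the case $\theta_0=0$. We assume (\ref{light}) with $\theta_0=0$ throughout this section.

A \emph{bump} is a smooth function supported in $[-R,R]$ whose derivative of each order is bounded in terms of $L$ and the order. A bump $m$ is \emph{cancellative} if $m(0)=0$. By (\ref{bump}), every bump satisfies
\begin{equation}\label{N}
\big[m(|I|A_j)f_j\big]_I\lesssim\sigma_j\qquad(I\in\I).
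\end{equation}

\subsection{A local square function estimate.}

Fix $J\in\I$. Put
\begin{gather*}
\I_k:=\{I\in\I(J):|I|=2^{-k}\},\qquad U_k:=\bigcup_{I\in\I_k}I,\\
\B_k:=\{I\in\I_k:3I\not\subset U_{k+1}\},\qquad\B:=\bigcup_k\B_k .
\end{gather*}
For $2^{-k}\le|J|$ the sets $U_k$ decrease, and they are eventually empty. The closures of the intervals of $\B_k$ cover both $\partial U_k$ and $U_k\setminus U_{k+1}$.

\begin{lem}\label{lem:pack}
For every dyadic $J'\subset J$ we have $\sum_{I\in\B,\,I\subset J'}|I|\lesssim|J'|$.
\end{lem}

\begin{proof}
We may assume that $J'\in\I$. Let $I\in\B_k$ with $I\subset J'$, and choose $x\in3I\setminus U_{k+1}$. If $x\notin J'$, put $J'':=J'$. Otherwise let $J''\subset J'$ be the maximal dyadic interval that contains $x$ and is not in $\I$; note that $I\not\subset J''$. In both cases $|I|\le2|J''|$, and the closure of $3I$ contains an endpoint of $J''$. So the intervals $I$ attached to a given $J''$ have total length $O(|J''|)$. The intervals $J''\neq J'$ are disjoint, which gives the lemma.
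\end{proof}

\begin{prop}\label{prop:square}
For every cancellative bump $m$, every $j$ and every dyadic interval $J$,
$$\sum_{I\in\I(J)}|I|\,\big[m(|I|A_j)f_j\big]_I^2\lesssim\sigma_j^2|J| .$$
\end{prop}

\begin{proof}
We drop the index $j$, so that $a$ stands for $a_j$ and $\beta$ for $\beta_j$. We may assume that $J\in\I$.

Since $a$ is Lipschitz, there are smooth functions $\tau_k:\R\to[0,1]$ with $|\tau_k^{(n)}|\lesssim_n2^{-kn}$ which equal $1$ on $\{|a|\le R2^k\}$ and vanish on $\{|a|\ge R2^{k+1}\}$. Put
$$s_k:=\sin(\pi\tau_k/2),\qquad d_k:=s_{k+1}\cos(\pi\tau_k/2).$$
Then $s_{k+1}^2=s_k^2+d_k^2$. Let $v_k:=\phi(2^{-k}A/(4R))f$. If $b$ is one of $s_k,s_{k+1},d_k$, then $b(D)f=b(D)v_k$. By (\ref{bump}) and Lemma \ref{lem:off},
\begin{equation}\label{vk}
\int\big(|v_k|^2+|b(D)f|^2\big)w_I^\beta\lesssim\sigma^2|I|\qquad(I\in\I_k).
\end{equation}

\step{First step: telescoping.}
For the same three symbols $b$,
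$$\int_{U_k}|b(D)f|^2=\big\langle\one_{U_k}b^2(D)v_k,v_k\big\rangle+\big\langle[b(D),\one_{U_k}]\,b(D)v_k,v_k\big\rangle .$$
The commutator is a sum of operators $\pm\one_{I'}b(D)\one_{I''}$, where $I'$ and $I''$ are dyadic of length $2^{-k}$ and exactly one of them lies in $U_k$. By Lemma \ref{lem:off}, such an operator has norm $O((1+2^k\dist(I',I''))^{-100})$ on $L^2$.

Some $I\in\B_k$ lies between $I'$ and $I''$, or equals one of them. By (\ref{vk}), the norms of $v_k$ and $b(D)v_k$ in $L^2(I'\cup I'')$ are $O(\sigma|I|^{1/2}(1+2^k\dist(I',I''))^2)$. Summing first over the pairs attached to a fixed $I$, we see that the commutator term is $O(\sigma^2\sum_{I\in\B_k}|I|)$. Therefore
$$\int_{U_k}|d_k(D)f|^2\le\int_{U_k}\big(|s_{k+1}(D)f|^2-|s_k(D)f|^2\big)+C\sigma^2\sum_{I\in\B_k}|I| .$$
We sum over $k$ and use (\ref{vk}) and Lemma \ref{lem:pack}:
\begin{equation}\label{inside}
\sum_k\int_{U_k}|d_k(D)f|^2\le\sum_k\int_{U_k\setminus U_{k+1}}|s_{k+1}(D)f|^2+C\sigma^2|J|\lesssim\sigma^2|J| .
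\end{equation}

\step{Second step: the tails.}
Put $W_k:=\sum_{I\in\I_k}w_I^{\beta+1/2}$ and $d\nu_k:=|d_k(D)f|^2dx$. We show that
\begin{equation}\label{tails}
\sum_k\int W_k\,d\nu_k\lesssim\sigma^2|J| .
\end{equation}
Only those $k$ with $U_k\neq\emptyset$ matter. Let $\delta_k(x):=2^k\dist(x,U_k)$. Then
$$W_k\lesssim(1+\delta_k)^{1/2-\beta},\qquad\delta_{k+1}\ge2\delta_k .$$

The integrals over $U_k$ are controlled by (\ref{inside}). The set $\{0<\delta_k<1\}$ is covered by the intervals $3I$ with $I\in\B_k$, so it is controlled by (\ref{vk}) and Lemma \ref{lem:pack}. Outside $3J$ we have $W_k\lesssim(2^k|J|)^{1/2}w_I^\beta$ for any single $I\in\I_k$. This region contributes $O(\sigma^2(2^{-k}|J|)^{1/2})$, and these terms sum to $O(\sigma^2|J|)$.

It remains to treat the sets $X_{k,l}:=\{x\in3J:2^l\le\delta_k(x)<2^{l+1}\}$, for $l\ge0$. Choose a maximal $2^{l-k}$-separated subset of $X_{k,l}$, and let $n_{k,l}$ be its cardinality. By (\ref{vk}), the interval of radius $2^{l-k}$ around one of its points has $\nu_k$-measure $O(\sigma^22^{-k}2^{l\beta})$. Hence
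$$\int_{X_{k,l}}W_k\,d\nu_k\lesssim\sigma^22^{-l/2}\,n_{k,l}2^{l-k}.$$
The open intervals of half this radius are disjoint. They lie in the set $\{x\in7J:2^{l-1}\le\delta_k(x)\le2^{l+2}\}$. For fixed $l$, a point belongs to this set for at most four values of $k$. So $\sum_kn_{k,l}2^{l-k}\lesssim|J|$, and summing over $l$ gives (\ref{tails}).

\step{Third step: return to the rough symbol.}
We have $\sum_{l\ge1}d_{k-l}^2=s_k^2-\one_{a=0}$. Since $m$ is a cancellative bump,
$$m(2^{-k}A)f=\sum_{l\ge1}b_{k,l}(D)\,d_{k-l}(D)f,\qquad b_{k,l}:=m(2^{-k}a)\,d_{k-l}.$$
The condition $m(0)=0$ gives $|b_{k,l}^{(n)}|\lesssim2^{-l}2^{(l-k)n}$ for $n=0,1$, and for every $n$ when $j=1$. By Lemma \ref{lem:off}, $b_{k,l}(D)$ has norm $O(2^{-l})$ on $L^2(w_{I'}^{\beta+1/2})$ whenever $|I'|=2^{l-k}$.

The sum of $w_I^{10}$ over the dyadic $I\subset I'$ of length $2^{-k}$ is $O(w_{I'}^{10})$. Let $J^{(l)}$ be the $l$-th dyadic ancestor of $J$. The $l$-th ancestors of the intervals of $\I(J)$ belong to $\I(J^{(l)})$. So (\ref{tails}) for $J^{(l)}$ and Minkowski's inequality give
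$$\Big(\sum_{I\in\I(J)}|I|\,[m(|I|A)f]_I^2\Big)^{1/2}\lesssim\sum_{l\ge1}2^{-l}\big(\sigma^22^l|J|\big)^{1/2}\lesssim\sigma|J|^{1/2}.$$
This is the desired estimate.
\end{proof}

\subsection{End of the proof.}

We may assume that $J\in\I$. Let $m_1,m_2,m_3$ be bumps, at least two of which are cancellative. Then (\ref{lochol}), (\ref{N}) and Proposition \ref{prop:square} give
\begin{equation}\label{two}
\sum_{I\in\I(J)}\int w_I^{20}\prod_{j=1}^3\big|m_j(|I|A_j)f_j\big|\lesssim\sigma_1\sigma_2\sigma_3|J| .
\end{equation}
The term $\Lambda(I,t/|I|)$ is built from the bumps $\psi_j(\cdot-t)$. If $|t|\le3$, those with $j=2,3$ are cancellative, and (\ref{two}) proves the theorem.

So let $|t|>3$. Now $\psi_1(\cdot-t)$ is cancellative. For $j=2,3$, the bump $\psi_j(\cdot-t)-\psi_j(-t)\phi$ is also cancellative. By (\ref{two}), it remains to estimate
$$\Pi:=\sum_k\int F_k\,g_k\overline{h_k},$$
where
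\begin{gather*}
\Theta_k:=\sum_{I\in\I_k}\chi_I,\qquad F_k:=\Theta_k\cdot\psi_1(2^{-k}D-t)f_1,\\
g_k:=\phi(2^{-k}A_2)f_2,\qquad h_k:=\phi(2^{-k}A_3)f_3 .
\end{gather*}

The spectrum of $F_k$ lies in $\{2^k\le|\xi|\le R2^k\}$. Put
$$F_{\le k}:=\sum_{l\le k}F_l,\qquad F:=\sum_lF_l,\qquad F^*:=\M F+\Big(\sum_l(\M F_l)^2\Big)^{1/2}.$$
By almost orthogonality and Proposition \ref{prop:square}, $\|F^*\|_2^2\lesssim\sum_l\|F_l\|_2^2\lesssim\sigma_1^2|J|$. Also
$$F_{\le k}=\phi(2^{-k}D/R)\Big(F-\sum_{k<l\le k+\log_2(2R)}F_l\Big),$$
so (\ref{peetre}) gives
\begin{equation}\label{nontang}
|F_{\le k}|\lesssim w_I^{-1}\inf_IF^*\qquad(I\in\I_k).
\end{equation}
We shall use Carleson's embedding in the following form. If $c_I\ge0$ and $\sum_{I\subset J'}c_I\lesssim\sigma_2\sigma_3|J'|$ for all dyadic $J'\subset J$, then
\begin{equation}\label{carl}
\sum_{I\subset J}c_I\inf_IF^*\lesssim\sigma_2\sigma_3\int_JF^*\lesssim\sigma_1\sigma_2\sigma_3|J| .
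\end{equation}

Write $P_k:=g_k\overline{h_k}$. Splitting $F_k=(1-\Theta_k)F_k+\Theta_kF_k$ and summing by parts, we get $\Pi=\Pi_1+\Pi_2-\Pi_3$, with
\begin{gather*}
\Pi_1:=\sum_k\int(1-\Theta_k)F_kP_k,\qquad
\Pi_2:=\sum_k\int(\Theta_k-\Theta_{k+1})F_{\le k}P_{k+1},\\
\Pi_3:=\sum_k\int\Theta_kF_{\le k}\,(P_{k+1}-P_k).
\end{gather*}
Only the terms with $U_k\ne\emptyset$ can be nonzero.

\step{The terms $\Pi_1$ and $\Pi_2$.}
On an interval that meets no member of $\B_k$, the functions $\one_{U_k}$ and $\one_{U_{k+1}}$ are equal to the same constant. Since $\chi$ is a Schwartz function of integral $1$,
$$|\Theta_k(1-\Theta_k)|+|\Theta_k-\Theta_{k+1}|\lesssim\sum_{I\in\B_k}w_I^{100}.$$
So $|\Pi_1|\lesssim\sigma_1\sigma_2\sigma_3|J|$ by (\ref{lochol}), (\ref{N}) and Lemma \ref{lem:pack}. By (\ref{nontang}) and (\ref{N}),
$$|\Pi_2|\lesssim\sum_{I\in\B}\sigma_2\sigma_3|I|\inf_IF^* ,$$
and we conclude with Lemma \ref{lem:pack} and (\ref{carl}).

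\step{The term $\Pi_3$.}
We have
$$P_{k+1}-P_k=(g_{k+1}-g_k)\overline{h_{k+1}}+g_k\overline{(h_{k+1}-h_k)}.$$
We treat the first product. The second is handled in the same way, using the other half of (\ref{geom}).

Fix an integer $N=N(L)$ with $4LR\,2^{-N}<1/2$, and split $h_{k+1}=(h_{k+1}-h_{k-N})+h_{k-N}$. Both $g_{k+1}-g_k$ and $h_{k+1}-h_{k-N}$ come from cancellative bumps. By Proposition \ref{prop:square}, the numbers
$$c_I:=|I|\,[g_{k+1}-g_k]_I\,[h_{k+1}-h_{k-N}]_I\qquad(I\in\I_k)$$
satisfy the hypothesis of (\ref{carl}). Together with (\ref{nontang}), this bounds the part of $\Pi_3$ that contains $h_{k+1}-h_{k-N}$.

For the other part we claim that
$$\int\Theta_kF_{\le k-N}\,(g_{k+1}-g_k)\,\overline{h_{k-N}}=0 .$$
Indeed, let $\xi$ be a frequency of $\Theta_kF_{\le k-N}$ and let $\xi+\eta$ be a frequency of $h_{k-N}$. Then $|\xi|\le(\frac1{4L}+R2^{-N})2^k$ and $|a_3(\xi+\eta)|\le2^{k-N+1}$. By (\ref{geom}),
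$$|a_2(\eta)|\le2L|\xi|+L|a_3(\xi+\eta)|<2^k .$$
So the Fourier transform of $g_{k+1}-g_k$ vanishes at $\eta$, which proves the claim.

In this part we may therefore replace $F_{\le k}$ by $\sum_{0\le l<N}F_{k-l}$. We have
$$|\Theta_kF_{k-l}|\lesssim\sum_{I\in\I_k}w_I^{20}\,\big|\psi_1(2^l|I|D-t)f_1\big| ,$$
and $\psi_1(2^l\cdot-t)$ is a cancellative bump. So (\ref{two}) applies to each of the $N$ resulting sums. This completes the proofs of Theorems \ref{thm:tent} and \ref{thm:graph}.\qed

\section{More general domains.}\label{sec:domains}

\begin{proof}[Proof of Theorem \ref{thm:cone} (i)]
The local $L^2$ range is symmetric. So after a permutation of the frequencies, we may assume that $\K$ contains neither the line $\eta=0$ nor the line $\xi+\eta=0$. On the half cone $\{s\ge|t|\}$, each of the linear forms $\eta$ and $\xi+\eta$ then has constant sign and modulus comparable to $s$.

Along the graph $t=\gamma(s)$, both forms are therefore bi-Lipschitz functions of $s$. Hence the graph has an equation $\xi+\eta=\varphi(\eta)$, with $\varphi$ bi-Lipschitz and $L=L(\K)$. Up to a null set, the $\K$-domain is $\Omega_a$ or its complement, and Theorem \ref{thm:graph} applies.

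If $\K$ contains no degenerate direction, this argument works for every permutation. We obtain the range of Theorem \ref{thm:graph}, the same range with $p$ and $q$ exchanged, and by duality the range $2<p,q<\infty$. Bilinear interpolation gives $1<p,q<\infty$, $r>2/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Let $z\in\partial\Omega$. Choose a cone $\K$ around the tangent direction at $z$, so narrow that it contains at most one degenerate direction. Near $z$, the domain $\Omega$ coincides with a $\K$-domain. By compactness and a partition of unity, $\one_\Omega$ is a finite sum of functions $\omega\one_{\Omega'}$. Here $\omega\in C_c^\infty(\R^2)$, and $\Omega'$ is either such a $\K$-domain or the whole plane.

Write $\omega(\xi,\eta)=\iint k(y,y')e^{i(y\xi+y'\eta)}dy\,dy'$ with $k\in L^1$. The operator with symbol $\omega\one_{\Omega'}$ is
$$\iint k(y,y')\,T_{\Omega'}\big(f(\cdot+y),g(\cdot+y')\big)\,dy\,dy' .$$
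Since $r>1$, it is bounded by Minkowski's inequality and Theorem \ref{thm:cone} (i).
\end{proof}

\section{Counterexamples.}\label{sec:counter}

For finite sums $f=\sum c_\xi e^{i\xi x}$ and $g=\sum c'_\eta e^{i\eta x}$, put
$$T_\Omega(f,g):=\sum_{(\xi,\eta)\in\Omega}c_\xi c'_\eta e^{i(\xi+\eta)x}.$$
Let $\|f\|_{(p)}^p$ be the mean value of $|f|^p$ over the line, and let $\|f\|_{(\infty)}:=\|f\|_\infty$. These quantities are invariant under dilations and modulations. We recall de Leeuw's argument.

\begin{lem}\label{lem:leeuw}
Let $\Omega$ be a multiplier of type $(p,q)$. There is a constant $C$ such that $\|T_\Omega(f,g)\|_{(r)}\le C\|f\|_{(p)}\|g\|_{(q)}$ for all finite sums none of whose pairs $(\xi,\eta)$ lies on $\partial\Omega$.
\end{lem}

\begin{proof}
Fix a nonzero Schwartz function $u$ with compact spectrum, and let $u_\varepsilon(x):=u(\varepsilon x)$. For small $\varepsilon$ we have $T_\Omega(fu_\varepsilon,gu_\varepsilon)=u_\varepsilon^2\,T_\Omega(f,g)$. By almost periodicity, $\varepsilon^{1/p}\|fu_\varepsilon\|_p\to\|f\|_{(p)}\|u\|_p$ as $\varepsilon\to0$, and likewise for the other two functions. Now pass to the limit in (\ref{holder}).
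\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (ii).}

Enumerate all finite sequences of signs. For the $n$-th sequence, choose $b_n\in C_c^\infty((2^{-n},2^{-n+1}))$ which takes these values on an arithmetic progression. Put $a:=\sum c_nb_n$, with $c_n>0$ so small that $a\in C^\infty$ and $|a'|\le1/2$.

Let $\Omega$ coincide with $\Omega_a$ near the segment $\{0\}\times[0,1]$, and suppose that $\Omega$ is a multiplier of type $(p,q)$. Apply Lemma \ref{lem:leeuw} with $f=1$, and with $g$ having its spectrum in one of the progressions. Consider $2T_\Omega(1,g)-g$ and use $r\le q$. We obtain, for all $N$, all signs $\varepsilon_k$ and all coefficients $g_k$,
$$\Big\|\sum_{k=1}^N\varepsilon_kg_ke^{ikx}\Big\|_{(r)}\le C\,\Big\|\sum_{k=1}^Ng_ke^{ikx}\Big\|_{(q)} .$$
Take the Rudin--Shapiro signs, for which every norm $\|\sum\varepsilon_ke^{ikx}\|_{(s)}$, $0<s\le\infty$, is comparable to $\sqrt N$. The choice $g_k=1$ forces $q\ge2$. The choice $g_k=\varepsilon_k$ forces $r\le2$. With $\Omega=\Omega_a$, this proves the assertion made after Theorem \ref{thm:graph}.

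Finally take a large square with rounded corners. Insert the graph of $a$ in a vertical side, and its mirror image in a horizontal side. For the resulting $C^\infty$ domain, $p\ge2$ is necessary as well.\qed

\subsection{Proof of Theorems \ref{thm:main} (iii) and \ref{thm:cone} (ii).}

\begin{prop}\label{prop:counter}
Suppose that the directions of the lines $\xi=0$ and $\eta=0$ are interior to $\K$. For every $n$ there are a $\K$-domain $\Omega$ and trigonometric polynomials $f,g$ bounded by $1$, with no frequency pair on $\partial\Omega$, such that
$$\|T_\Omega(f,g)\|_{(1/2)}\ge c\sqrt n .$$
Here $c>0$ is an absolute constant.
\end{prop}

\begin{proof}
{\bf First step: a construction on a torus.}
Call the binary words of length less than $n$ \emph{nodes}, and those of length $n$ \emph{leaves}. Write $v\preceq w$ if $v$ is a prefix of $w$. Consider a torus with one variable $x_v$ for each node $v$, and two variables $y_w,z_w$ for each leaf $w$.

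Let $P_0$ be the Fej\'er mean of order $N$ of $\one_{(0,\pi)}$, and let $P_1:=1-P_0$. Both are nonnegative with mean $1/2$. For leaves put $F_w:=e^{iy_w}$ and $G_w:=e^{iz_w}$. For nodes put
$$F_v:=P_0(x_v)F_{v0}+P_1(x_v)F_{v1},\qquad G_v:=P_0(x_v)G_{v0}+P_1(x_v)G_{v1}.$$
Then $|F_\emptyset|\le1$ and $|G_\emptyset|\le1$. Define also $\Pi_\emptyset:=1$, $\Pi_{v\epsilon}:=\Pi_vP_\epsilon(x_v)$ and
$$W:=\frac14\sum_{v\text{ node}}\Pi_v^2\,F_{v0}\,G_{v1}.$$

As $N\to\infty$, $W$ converges boundedly almost everywhere to the same expression with $P_0=\one_{(0,\pi)}$. In this limit, fix the variables $x_v$. Exactly one leaf $w^*$ has $\Pi_{w^*}=1$, and only the $n$ nodes $v\preceq w^*$ contribute to $W$. Such a node contributes $\frac14e^{i(y_w+z_{w'})}$, where one of $w,w'$ is $w^*$ and the other branches off from $w^*$ at $v$.

Each of these $n$ characters involves a variable that the others do not. So they are independent and uniformly distributed on the circle. By Khintchine's inequality, we can fix $N$ so that $\|W\|_{L^{1/2}}\gtrsim\sqrt n$ on the torus.

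\step{Second step: passage to the line.}
Number the variables $1,2,3,\dots$, starting with the $x_v$ in order of nondecreasing length of $v$. Let $M$ be a large integer, and replace the $k$-th variable by $M^kx$. Denote by $X_v,Y_w,Z_w$ the powers of $M$ attached to $x_v,y_w,z_w$.

Let $f$, $g$ and $W^\flat$ be the functions of $x$ obtained from $F_\emptyset$, $G_\emptyset$ and $W$. As $M\to\infty$ the substitution becomes equidistributed in the torus, so $\|W^\flat\|_{(1/2)}\gtrsim\sqrt n$ for large $M$. In what follows, constants in $O(\cdot)$ may depend on $n$ and $N$ but not on $M$.

The frequency pairs of $(f,g)$ belong to the set $\Sigma$ of points
$$\Big(Y_w+\sum_{u\preceq w}k_uX_u,\ \ Z_{w'}+\sum_{u\preceq w'}k_u'X_u\Big).$$
Here $w,w'$ are leaves, $u$ runs over nodes, and the \emph{digits} $k_u,k_u'$ are integers in $[-N,N]$. For large $M$ this representation is unique.

A point $e\in\Sigma$ is a \emph{centre} if, for some node $v$,
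$$v0\preceq w,\qquad v1\preceq w',\qquad k_u=k_u'=0\quad\text{for all }u\preceq v .$$
We then put $\ell(e):=X_v$. The \emph{cluster} of $e$ consists of the points obtained from $e$ by choosing freely the digits at the strict prefixes of $v$. Since $P_0$ and $P_1$ have mean $1/2$, the part of the product $fg$ that comes from the union of the clusters is exactly $W^\flat$.

For large $M$ we have the following properties.
\begin{enumerate}
\item[(a)] The cluster of $e$ lies within $O(\ell(e)/M)$ of $e$. Every other point of $\Sigma$ is at distance at least $\ell(e)/2$ from $e$.
\item[(b)] If $e\neq e'$ are centres, then $|e-e'|\ge\frac M2\max(\ell(e),\ell(e'))$, and $e-e'$ makes an angle $O(1/M)$ with one of the coordinate axes.
\end{enumerate}
For (a), a point outside the cluster differs from $e$ in a leaf, or in a digit at $v$ or at a descendant of $v$.

For (b), consider the largest power of $M$ whose coefficient differs in $e$ and $e'$. If the pairs of leaves differ, this power is some $Y_w$ or some $Z_{w'}$. The former occurs only in first coordinates and the latter only in second coordinates. If the pairs of leaves agree, then $v$ is the same for both centres, and the power is $X_u$ with $v0\preceq u$ or $v1\preceq u$. It occurs only in the first coordinate in the former case, and only in the second in the latter. In all cases the power is at least $M\max(\ell(e),\ell(e'))$. This proves (b).

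\step{Third step: two graphs.}
Both axes are interior to $\K$. So by (b) there is $\kappa=\kappa(\K)>0$ such that, for large $M$, the centres lie on the graph $t=\gamma_0(s)$ of a piecewise linear $(1-\kappa)$-Lipschitz function. For a small $\varepsilon=\varepsilon(\K)>0$ put
$$\gamma_\pm(s):=\gamma_0(s)\pm\kappa\sum_{e\text{ centre}}\big(\varepsilon\ell(e)-|s-s(e)|\big)_+ .$$
By (b) the summands have disjoint supports, so $\gamma_\pm$ are $1$-Lipschitz.

The open region between the two graphs has one component for each centre $e$. This component lies within $\ell(e)/4$ of $e$, and it contains a disc around $e$ of radius $c(\K)\ell(e)$. By (a), for large $M$ the points of $\Sigma$ in this region are exactly those of the clusters. This remains true if we add the same small constant to $\gamma_+$ and $\gamma_-$, and we choose the constant so that both graphs avoid $\Sigma$.

With $\Omega_\pm:=\{t>\gamma_\pm(s)\}$ we obtain
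$$T_{\Omega_-}(f,g)-T_{\Omega_+}(f,g)=W^\flat .$$
So one of the two domains has the required property.
\end{proof}

We now glue these examples together. For each $n$, modify the graph far from the frequency pairs, so that it becomes the graph of a compactly supported $1$-Lipschitz function. Then dilate the frequency plane and translate it along the $s$-axis. We can arrange that the support and the $s$-coordinates of the frequency pairs lie in $(2^{-n},2^{-n+1})$, and that the pairs satisfy $|t|<1$.

The sum $\gamma$ of the resulting functions is $1$-Lipschitz. For $1\le p,q\le\infty$ we have $r\ge1/2$. So Lemma \ref{lem:leeuw} and Proposition \ref{prop:counter} show that neither the $\K$-domain $\{t>\gamma(s)\}$ nor the bounded Lipschitz domain
$$\{-1<s<2,\ \gamma(s)<t<2\}$$
is a multiplier of type $(p,q)$.

With $s=\xi+\eta$ and $t=(\eta-\xi)/2$, this proves Theorem \ref{thm:main} (iii). It also proves Theorem \ref{thm:cone} (ii), since a permutation of the frequencies carries any two degenerate directions to the two axes. Corollary \ref{cor} follows from Theorem \ref{thm:cone} applied to the cones $\{|\xi|\le c|\eta|\}$.\qed

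\begin{rem}
Two endpoint questions are not settled here. The first is whether smooth domains are multipliers on the boundary of the local $L^2$ range, for instance when $q=2<p<\infty$. The second concerns the cones between the two cases of Theorem \ref{thm:cone}, which have a degenerate direction on their boundary. In particular, we do not know whether the first assertion of Corollary \ref{cor} holds when $\|a'\|_\infty=1$.
\end{rem}

\end{document}
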